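# Hyperbolic volume and Weil–Petersson distance, uniformly in the genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brock proved that the volumes of quasi-Fuchsian convex cores and of mapping tori are comparable to Weil–Petersson distances, with constants depending on the surface. The best known constants in the lower bound decay superexponentially in the genus. We prove the lower bound with a universal constant, and we determine the optimal comparison between renormalized volume and Weil–Petersson distance in every genus and at every scale. We also show that the volume of a closed hyperbolic mapping torus lies between 1/2 and 3/2 times the stable translation length of its monodromy in the $L^1$ Weil–Petersson metric.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$, with hyperbolic area $A=4\pi(g-1)$ and Teichmüller space $\mathcal T$. For $X,Y\in\mathcal T$, let $V_C(X,Y)$ and $V_R(X,Y)$ be the convex core volume and the renormalized volume of the quasi-Fuchsian manifold with conformal boundary $\overline X\sqcup Y$. The letters $c,C$ denote positive **universal** constants, which may change from line to line.

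Brock [Br1, Br2] proved that $V_C(X,Y)$ is coarsely comparable to $d_{WP}(X,Y)$. He also proved that the volume of a pseudo-Anosov mapping torus $M_f$ is comparable to the translation length $\|f\|_{WP}$. His constants depend on $S$.

### Previous results

The upper bounds on volume are well understood. Schlenker [Sc] proved $V_R\le\frac32\sqrt A\,d_{WP}$. Brock–Bromberg [BrB] and Kojima–McShane [KM] deduced $\operatorname{vol}(M_f)\le\frac32\sqrt A\,\|f\|_{WP}$, and Rudd [Ru] recently improved the numerical constant.

Much less was known about the lower bounds.

- Aougab–Taylor–Webb [ATW] obtained an effective lower bound. Its multiplicative constant decays exponentially, with exponent of order $g\log g$ (see the account in [BBB2, §1.2]).
- Bridgeman–Brock–Bromberg [BBB2] proved $V_R\ge a(S)(d_{WP}-\delta)$, with $\delta$ universal and $a(S)$ ineffective. They note that even under an optimistic hypothesis on skinning maps, their constant decays exponentially with exponent of order $g^2$.

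### New results

We show that the constant need not decay at all.

**Theorem A.** *For every $g\ge2$ and all $X,Y\in\mathcal T$, with $d=d_{WP}(X,Y)$,*
$$c\,\min\{d^2,\,d\}\ \le\ V_R(X,Y)\ \le\ C\,\min\{d^2,\,\sqrt g\,d\}.$$
*For every $g\ge2$ and every $d>0$, each bound is attained up to a universal factor. The lower bound also holds for $V_C$.*

**Corollary B.** *If $f$ is a pseudo-Anosov mapping class of any oriented surface of finite type, with or without punctures, then*
$$\operatorname{vol}(M_f)\ge c\,\|f\|_{WP}.$$

Thus a bound on the volume of a hyperbolic 3-manifold bounds the Weil–Petersson translation lengths of all its monodromies, whatever the topology of the fibers.

By Theorem A, Weil–Petersson distance determines large volumes only up to a factor of order $\sqrt g$. A different metric determines them up to a universal factor. For a tangent vector $v$ at $X$, put
$$\|v\|_p=\inf\{\|\mu\|_{L^p(X,dA)}:\ \mu\text{ is a bounded Beltrami differential representing }v\},$$
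where $dA$ is hyperbolic area. Let $d_p$ be the resulting path metric. Then $d_2=d_{WP}$, $d_\infty$ is the Teichmüller metric, and $d_1\le\sqrt A\,d_2\le A\,d_\infty$. Write $\tau_p(f)=\lim_n d_p(X,f^nX)/n$.

**Theorem C.** *Let $X,Y\in\mathcal T$.*

1. *Put $D(X,Y)=\inf_{Z\in\mathcal T}\{d_2(X,Z)^2+d_1(Z,Y)\}$. Then*
$$\tfrac1{150}D(X,Y)\le V_R(X,Y)\le C\,D(X,Y).$$
2. *For $0<\kappa<\frac12$,*
$$\kappa\big(d_1(X,Y)-A\operatorname{artanh}2\kappa\big)\le V_R(X,Y)\le\tfrac32 d_1(X,Y).$$
3. *For every pseudo-Anosov mapping class $f$ of $S$,*
$$\tfrac12\tau_1(f)\le\operatorname{vol}(M_f)\le\tfrac32\tau_1(f).$$

The upper bounds in (2) and (3) follow directly from Schlenker's argument; compare also McMullen's notes [Mc] on $L^p$ metrics. The lower bounds, and the formula (1), are new.

Our starting point is the uniform sup-norm estimate of Bridgeman and Wu [BW]. In dual form it says that $\|v\|_2\le\sqrt{2/\ell}\,\|v\|_1$, where $\ell$ is the minimum of the systole and $2\operatorname{arsinh}1$. The systole cannot be removed from this infinitesimal inequality. We remove it at the level of distances.

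**Theorem D.** $d_2\le C\big(\sqrt{d_1}+d_1\big)$.

Finally, we obtain polynomial constants in the combinatorial form of Brock's theorem. Let $P_X$ be a pants decomposition that contains all simple closed geodesics of $X$ of length less than $1$, and whose curves have length at most $26(g-1)$. The proof of Bers' theorem in [Bu, Ch. 5] provides one. Let $d_{\mathcal P}$ denote distance in the pants graph.

**Corollary E.** $d_{\mathcal P}(P_X,P_Y)\le Cg^2\log g\,\big(V_C(X,Y)+1\big)$.

### Method

The idea of descending along $V_R$ comes from [BBB2]. It is also used in [BBVW] for universal Teichmüller space, where there are no thin parts. On $\mathcal T$, the difficulty is that the Weil–Petersson gradient of $V_R(X,\cdot)$ can be arbitrarily small far from $X$.

We descend in the metric $d_1$ instead. The slope is then the sup norm of a Schwarzian derivative, so the Ahlfors–Weill theorem applies wherever the slope is less than $1/2$. Theorem D, proved in §§3–4, identifies the completion of $d_1$ and converts $d_1$-bounds to Weil–Petersson bounds. In §5 we show that the descent cannot stop at a noded surface. The remaining results follow in §§6–7.

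## 2. Background

Write the hyperbolic metric as $\rho|dz|^2$. For a holomorphic quadratic differential $\phi$, let $\|\phi\|_p$ be the $L^p(dA)$ norm of $|\phi|/\rho$, and put $\langle\phi,\mu\rangle=\int\phi\mu\,dx\,dy$. The norm dual to $\|v\|_1$ is $\|\phi\|_\infty$. In particular, $\|\cdot\|_1$ is a continuous Finsler norm. Each tangent vector has a unique *harmonic* representative $\bar\phi/\rho$.

With $X$ fixed, let $\phi_Y$ be the Schwarzian derivative of the Riemann map onto the component of the domain of discontinuity that covers $Y$. It is a holomorphic quadratic differential on $Y$. We use the following known facts.

**(V1)** $V_R(X,\cdot)$ is smooth, and its differential at $Y$ is $\operatorname{Re}\langle\phi_Y,\cdot\rangle$. It is a Kähler potential for a universal positive multiple of the Weil–Petersson metric. See [TT, KS]; we use the normalization of [BBB2, Thm. 1.1].

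**(V2)** $V_R(X,X)=0$ and $0\le V_R\le V_C\le V_R+3A$. See [Sc, BBB1, BBB2].

**(S1)** (Kraus–Nehari, Kühnau–Lehto; see [Le].) $\|\phi_Y\|_\infty\le\frac32\tanh d_\infty(X,Y)$.

**(S2)** (Ahlfors–Weill; see [Le].) If $\|\phi_Y\|_\infty<\frac12$, there is a marking-preserving quasiconformal map $Y\to X$ whose Beltrami coefficient has modulus $2|\phi_Y|/\rho$ at every point. In particular, $d_\infty(X,Y)\le\operatorname{artanh}(2\|\phi_Y\|_\infty)$.

**(W)** The $d_2$-completion $\overline{\mathcal T}$ is the augmented Teichmüller space of marked noded surfaces. Each stratum is convex and is isometric to the product of the Weil–Petersson Teichmüller spaces of its pieces. A pseudo-Anosov class has an axis, so $\tau_2(f)=\|f\|_{WP}$. See [Ma, Wp, DW].

By (V1) and (S1),
$$V_R(X,\cdot)\text{ is }\tfrac32\text{-Lipschitz for }d_1.\tag{2.1}$$

We need two elementary estimates. On a conformally embedded cylinder $\{\zeta\in\mathbb C/\mathbb Z:|\operatorname{Im}\zeta|<h/2\}$ of height $h$, the Schwarz lemma gives
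$$\rho(\zeta)\le\frac{(\pi/h)^2}{\cos^2(\pi\operatorname{Im}\zeta/h)}.\tag{2.2}$$
The displacement formula for hyperbolic isometries gives
$$\sinh\operatorname{inj}(y)\le e^{d(x,y)}\sinh\operatorname{inj}(x).\tag{2.3}$$

**Lemma 2.1.** *Let $\mu$ be a harmonic Beltrami differential representing $v$, and put $i(x)=\min\{1,\operatorname{inj}(x)\}$. There is a universal constant $C_0$ such that*
$$\sup_{B(x,1)}|\mu|\le\frac{C_0}{i(x)}\int_{B(x,2)}|\mu|\,dA,\qquad\text{and}\qquad\int_X|\mu|\,dA\le3\|v\|_1 .$$

*Proof.* In the universal cover, the mean value inequality for holomorphic functions bounds $|\mu|$ at any point by $C$ times its integral over the unit ball about that point. By the Margulis lemma and (2.3), a ball of radius $2$ about a lift of $x$ projects at most $C/i(x)$-to-one. This gives the first inequality.

For a bounded Beltrami differential $\nu$, let $P\nu$ be its harmonic representative. In the disk model, the reproducing formula reads $P\nu(0)=\frac3\pi\int_{\mathbb D}\nu\,dx\,dy$. Any point can be moved to the origin, so $P$ has norm at most $3$ on $L^\infty$. Since $P$ is an orthogonal projection in $L^2(dA)$, duality gives the same bound on $L^1(dA)$. Now take the infimum over all $\nu$ representing $v$. ∎

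## 3. Two upper bounds for Weil–Petersson distance

**Lemma 3.1.** *If $h:X\to Y$ is a marking-preserving quasiconformal map with Beltrami coefficient $\mu$, then*
$$d_2(X,Y)^2\le\int_X\frac{|\mu|^2}{1-|\mu|^2}\,dA_X .$$

*Proof.* For $W\in\mathcal T$ and a marking-preserving map $w:W\to X$, put
$$\mathcal H=\frac{\rho_X(w)|w_z|^2}{\rho_W},\qquad \mathcal L=\frac{\rho_X(w)|w_{\bar z}|^2}{\rho_W}.$$
The Jacobian is $\mathcal H-\mathcal L$, and it has integral $A$. Hence the harmonic map minimizes $\int\mathcal L\,dA_W$ among continuous Sobolev maps in its homotopy class. Call the minimum $E(W)$. It vanishes only at $W=X$.

We use the following classical facts [Tr, Wf]. The function $E$ is smooth and proper on $\mathcal T$. The harmonic map is a diffeomorphism, and its Hopf differential $\Phi=\rho_X(w)w_z\overline{w_{\bar z}}\,dz^2$ is holomorphic. Moreover,
$$dE=-2\operatorname{Re}\langle\Phi,\cdot\rangle,\qquad \Delta\log\mathcal H=2\mathcal H-2\mathcal L-2 .$$
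Evaluating the last equation at a minimum of $\mathcal H$ gives $\mathcal H\ge1$. Therefore
$$\|\nabla E\|_2^2=4\int\mathcal H\mathcal L\,dA_W\ge4E .$$
So $\sqrt E$ has gradient of norm at least $1$ away from $X$. Its unit-speed descending gradient line from $Y$ stays in a compact set, and hence reaches $X$ within time $\sqrt{E(Y)}$. Thus $d_2(X,Y)^2\le E(Y)$.

Use $w=h^{-1}$ as a competitor. For this map,
$$\mathcal L=(\mathcal H-\mathcal L)\cdot\frac{|\mu|^2}{1-|\mu|^2}\circ w,$$
and a change of variables finishes the proof. ∎

The next lemma allows arbitrarily large distortion, provided it is shielded by long cylinders.

**Lemma 3.2.** *Suppose $X$ contains finitely many disjoint essential conformal cylinders*
$$N_j=\{\zeta\in\mathbb C/\mathbb Z:|\operatorname{Im}\zeta|<y_j+b_j\},\qquad y_j,b_j>0.$$
*Put $K_j=\{|\operatorname{Im}\zeta|\le y_j\}\subset N_j$. If $W$ is a quasiconformal deformation of $X$ whose Beltrami coefficient $\nu$ is supported in $\bigcup K_j$, then*
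$$d_2(X,W)^2\le64\pi\sum_j b_j^{-1}.$$

*Proof.* Each $N_j\setminus K_j$ consists of two cylinders of height $b_j$. They are conformally embedded in both $X$ and $W$. Stretch all these cylinders vertically by the factor $e^s$, obtaining smooth paths $X^s$ and $W^s$ for $s\ge0$.

The marked surface obtained by lengthening a cylinder does not depend on where in the cylinder the stretching is done. So the tangent vector to either path is represented by stretching only the middle half of each cylinder, at twice the rate. This Beltrami differential has modulus $1$ on the middle halves and vanishes elsewhere.

By (2.2), the middle half of a cylinder of height $h$ has hyperbolic area at most $2\pi/h$. Put $\beta=\sum b_j^{-1}$. Each path then has squared speed at most $4\pi\beta e^{-s}$, and so has total length at most $4\sqrt{\pi\beta}$.

The induced map $X^s\to W^s$ has the same Beltrami coefficient $\nu$ on $\bigcup K_j$, and it is conformal elsewhere. In $X^s$, the annulus $K_j$ lies at the center of a cylinder whose height tends to infinity. By (2.2), its area tends to zero. Since $\|\nu\|_\infty<1$ is fixed, Lemma 3.1 gives $d_2(X^s,W^s)\to0$. Hence $d_2(X,W)\le8\sqrt{\pi\beta}$. ∎

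## 4. Proof of Theorem D

Put $\delta_0=1/(600C_0)$.

**Proposition 4.1.** *If $d_1(X,Y)<\delta\le\delta_0$, then $d_2(X,Y)\le C\sqrt\delta$.*

*Proof.* **Step 1: an area-preserving map.** Choose a smooth path from $X$ to $Y$, parametrized by $[0,1]$, of $d_1$-length less than $\delta$. Let $\mu_t$ be the harmonic representatives of its tangent vectors.

Lift the path horizontally to hyperbolic metrics $g_t$ on $S$, so that $\partial_tg_t=2\operatorname{Re}(\rho_t\bar\mu_t\,dz^2)$; see [Tr]. This variation is trace-free, so all the $g_t$ have the same area form $dA$. The logarithm of the length of a tangent vector at $x$ changes at rate at most $|\mu_t(x)|$. Put
$$R(x)=\int_0^1|\mu_t(x)|\,dt .$$
By Lemma 2.1,
$$\int_SR\,dA\le3\delta.\tag{4.1}$$
The identity between $g_0$ and $g_1$ is $e^{R(x)}$-bi-Lipschitz at $x$. In either direction, its Beltrami coefficient has modulus at most $\tanh R(x)$.

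**Step 2: where the distortion can be large.** Let $i_t$ and $B_t$ denote the truncated injectivity radius and the balls of $g_t$. Put
$$m_t(x)=\int_{B_t(x,2)}|\mu_t|\,dA,\qquad M(x)=\int_0^1m_t(x)\,dt\le3\delta .$$
The function $t\mapsto i_t(x)$ is Lipschitz. When $i_t(x)<1$, a shortest essential loop at $x$ has length $2i_t(x)$ and lies in $B_t(x,1)$. Differentiating its length and using Lemma 2.1, we get for almost every $t$
$$|\partial_ti_t(x)|\le i_t(x)\sup_{B_t(x,1)}|\mu_t|\le C_0m_t(x).$$
Consequently
$$|i_t(x)-i_0(x)|\le C_0M(x)\le\tfrac1{200}.\tag{4.2}$$
If $i_0(x)\ge2C_0M(x)$, then $i_t(x)\ge i_0(x)/2$ for all $t$. Lemma 2.1 then gives $R(x)\le2C_0M(x)/i_0(x)\le1$. Therefore
$$R(x)>1\ \Longrightarrow\ i_0(x)<2C_0M(x)\le\tfrac1{100}.\tag{4.3}$$

By the collar lemma, the components of $\{i_0<1/2\}$ are disjoint annuli $U_\gamma$ about the simple closed $g_0$-geodesics $\gamma$ of length $\ell_\gamma<1$. Put
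$$a_\gamma=2C_0\int_{U_\gamma}R\,dA,\qquad\text{so that}\qquad\sum_\gamma a_\gamma\le6C_0\delta\le\tfrac1{100}.\tag{4.4}$$

Suppose $R(x)>1$, and let $U_\gamma$ contain $x$. By (2.3), (4.2) and (4.3), every $x'\in B_t(x,2)$ satisfies
$$i_0(x')\le e^2\sinh(0.015)+0.005<\tfrac12 .$$
Balls are connected, so $B_t(x,2)\subset U_\gamma$ for every $t$. Hence $2C_0M(x)\le a_\gamma$, and we conclude that
$$\{R>1\}\subset\bigcup_\gamma\{x\in U_\gamma:\ i_0(x)<a_\gamma\}.\tag{4.5}$$

**Step 3: shielding.** On $U_\gamma$ choose the standard coordinate $\zeta\in\mathbb C/\mathbb Z$, and put $y=\operatorname{Im}\zeta$. Then
$$g_0=\lambda(y)^2|d\zeta|^2,\qquad\lambda(y)=\frac{\ell_\gamma}{\cos(\ell_\gamma y)},\qquad\sinh i_0=\frac{\sinh(\ell_\gamma/2)}{\cos(\ell_\gamma y)}.$$
It follows that $\lambda\le4i_0$ on $U_\gamma$, and that $U_\gamma$ contains the whole cylinder $\{\lambda<1\}$.

For each $\gamma$ with $\ell_\gamma<4a_\gamma$, put
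$$K_\gamma=\{\lambda\le4a_\gamma\}=\{|y|\le y_\gamma\},\qquad b_\gamma=\frac1{8a_\gamma}.$$
By (4.5), $R\le1$ outside $K=\bigcup K_\gamma$. Since $|(1/\lambda)'|\le1$, we have $\lambda\le8a_\gamma<1$ for $|y|\le y_\gamma+b_\gamma$. So the cylinders $\{|y|<y_\gamma+b_\gamma\}$ lie in the annuli $U_\gamma$, and are disjoint.

**Step 4: conclusion.** Let $W$ be the conformal structure given by $g_1$ on $K$ and by $g_0$ elsewhere. By Lemma 3.2 and (4.4),
$$d_2(X,W)^2\le512\pi\sum a_\gamma\le C\delta .$$
The identity $Y\to W$ is conformal on $K$, and $dA_Y=dA$. By Lemma 3.1 and (4.1),
$$d_2(Y,W)^2\le\int_{\{R\le1\}}\sinh^2R\,dA\le2\int_SR\,dA\le6\delta .$$
The triangle inequality completes the proof. ∎

To prove Theorem D, take any $L>d_1(X,Y)$. Divide a path of length less than $L$ into $n=\lceil L/\delta_0\rceil$ pieces of equal length. Proposition 4.1 gives
$$d_2(X,Y)\le Cn\sqrt{L/n}\le C(\sqrt L+L).$$
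Now let $L\to d_1(X,Y)$. ∎

Since also $d_1\le\sqrt A\,d_2$, the two metrics are uniformly equivalent on each $\mathcal T$. **Hence $\overline{\mathcal T}$ is also the completion of $d_1$.**

## 5. Opening nodes decreases volume at a definite rate

Fix $X$ and put $F=V_R(X,\cdot)$. By (2.1), $F$ extends continuously to $\overline{\mathcal T}$. Bridgeman–Brock–Bromberg [BBB2] showed, by unbending, that $F$ can be decreased from its critical points on the boundary strata. We need a definite slope, at every boundary point.

**Proposition 5.1.** *For every $Z\in\overline{\mathcal T}\setminus\mathcal T$ there is $Z'\in\mathcal T$ with*
$$F(Z')+d_1(Z,Z')\le F(Z).$$

We first record a distortion estimate.

**Lemma 5.2.** *Let $T>3$. Let $G$ be holomorphic and injective on $\{|\operatorname{Im}\zeta|<T\}$, with $G(\zeta+1)=G(\zeta)+1$. Write $\mathcal SG$ for its Schwarzian. For $|\operatorname{Im}\zeta|\le T-2$,*
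$$|G'(\zeta)-1|+|\mathcal SG(\zeta)|\le Ce^{-2\pi(T-|\operatorname{Im}\zeta|)}.$$
*In particular, if $\zeta_\pm=\pm i(T-2)$, then $G(\zeta_+)-G(\zeta_-)=2iT+O(1)$.*

*Proof.* The function $N=G''/G'$ is periodic. Bieberbach's inequality gives $|N|\le4$ for $|\operatorname{Im}\zeta|\le T-1$. Since $G'$ is periodic, the constant Fourier coefficient $\int_0^1N$ lies in $2\pi i\mathbb Z$. As $4<2\pi$, it is zero. For $n\ne0$, the $n$-th coefficient has modulus at most $4e^{-2\pi|n|(T-1)}$.

Summing the Fourier series gives the asserted exponential bound for $N$, for $N'$, and for $\log G'-a$, where $a$ is a constant. The identity $\int_0^1G'=1$ forces $e^a=1+O(e^{-2\pi T})$. Finally, $\mathcal SG=N'-N^2/2$. The last assertion follows by integrating $G'$ along the imaginary axis. ∎

*Proof of Proposition 5.1.* In this proof only, the terms $O(\cdot)$ and $o(\cdot)$ may depend on $X$ and $Z$.

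**Step 1: the path.** Choose disjoint cusp neighborhoods in $Z$, identified with half-infinite cylinders of circumference $1$. Cut each at height $T$, and glue the two sides of each node with a fixed twist. This gives a surface $Z_T$ containing one cylinder $\{\zeta\in\mathbb C/\mathbb Z:|\operatorname{Im}\zeta|<T\}$ for each node.

The surfaces $Z_T$ differ by vertical stretching of these cylinders. Mark them compatibly with this stretching and with the marking of $Z$. This is the usual plumbing path, and $Z_T\to Z$ in $\overline{\mathcal T}$ as $T\to\infty$.

The tangent vector $\dot Z_T$ is represented by $-d\bar\zeta/d\zeta$ on the central bands $B=\{|\operatorname{Im}\zeta|<1/2\}$, and by zero elsewhere. If there are $m$ nodes, (2.2) gives
$$\|\dot Z_T\|_1\le(1+o(1))\,m\Big(\frac\pi{2T}\Big)^2.$$
Write $\phi_{Z_T}=\phi_T(\zeta)\,d\zeta^2$. We claim that, uniformly on each band,
$$\operatorname{Re}\phi_T\le-\Big(\frac32-o(1)\Big)\Big(\frac\pi{2T}\Big)^2.\tag{5.1}$$
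Given this, (V1) shows that $\frac d{dT}F(Z_T)\ge\|\dot Z_T\|_1$ for all $T$ beyond some $T_0$. Integrating over $[T_0,\infty)$ proves the proposition with $Z'=Z_{T_0}$.

**Step 2: the Schwarzian on a band.** Let $\theta_T$ be the quasi-Fuchsian representation of $\pi_1S$ associated with $(X,Z_T)$. Fix a Fuchsian model for the $X$ side, acting on the exterior of the unit disk. Normalize $\theta_T$ so that the equivariant Riemann map of that side has the form $\psi_T(z)=z+O(1/z)$.

Univalent maps of this form constitute a compact family, and their omitted sets lie in $\{|w|\le2\}$. In particular, this disk contains the limit set and the component $\Omega_T$ covering $Z_T$.

Fix one cylinder. Lift it, continuously in $T$, to an injective holomorphic map
$$f_T:\{|\operatorname{Im}\zeta|<T\}\to\Omega_T,\qquad f_T(\zeta+1)=\theta_T(\gamma)f_T(\zeta),$$
where $\gamma\in\pi_1S$ is fixed. Let $p_T,q_T$ be the fixed points of $\theta_T(\gamma)$. A branch of $\log\frac{f_T-p_T}{f_T-q_T}$ increases by a constant $L=L_T\ne0$ under $\zeta\mapsto\zeta+1$. Hence
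$$\frac{f_T-p_T}{f_T-q_T}=e^{LG},$$
where $G$ satisfies the hypotheses of Lemma 5.2. On $B$, therefore,
$$\mathcal Sf_T=-\tfrac12L^2G'^2+\mathcal SG=-\tfrac12L^2\big(1+O(e^{-2\pi T})\big)+O(e^{-2\pi T}).$$

The same computation applies to the Fuchsian uniformization of $Z_T$. There $L^2$ is replaced by $\ell^2$, where $\ell$ is the hyperbolic length of $\gamma$ on $Z_T$. By (2.2), $\ell\le\pi/(2T)$. By the chain rule, $\phi_T$ is $\mathcal Sf_T$ minus this Fuchsian Schwarzian.

By (S1) and (2.2), $\phi_T=O(T^{-2})$ on $B$. It follows that $L=O(1/T)$, and then that
$$\phi_T=\tfrac12(\ell^2-L^2)+O(e^{-2\pi T})\quad\text{on }B.\tag{5.2}$$

**Step 3: the complex length.** It suffices to prove (5.1) along a subsequence of any given sequence $T\to\infty$. So assume that $\psi_T$ converges to a univalent map $\psi$. Then $\theta_T$ converges to a representation $\theta_\infty$ with $\theta_\infty(\alpha)\circ\psi=\psi\circ\alpha$ for all $\alpha\in\pi_1S$.

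This identity shows that $\theta_\infty$ is faithful and that $\theta_\infty(\gamma)$ does not fix $\infty$. Hence the lower left entry $c_T$ of a matrix for $\theta_T(\gamma)$ in $SL_2(\mathbb C)$ is bounded away from zero, and
$$|p_T-q_T|=\frac{2|\sinh(L/2)|}{|c_T|}=O(|L|).\tag{5.3}$$

We next show that $f_T(\zeta_\pm)$ stays a definite distance from $q_T$. Cut the cusp cylinders of $Z$ at height $3$. The resulting open surface embeds in $Z_T$ for all $T>3$. The point $\zeta_+$ corresponds to a point, independent of $T$, in one of its components $Z_+$. Choose a lift $z_+$ of this point to the universal cover $\widetilde Z_+$.

Lift the embedding to an injective holomorphic map $j_T:\widetilde Z_+\to\Omega_T$ with $j_T(z_+)=f_T(\zeta_+)$. This map is $\theta_T$-equivariant through an injection $\pi_1Z_+\to\pi_1S$ whose image contains $\gamma$. The injection is independent of $T$, since all choices vary continuously with $T$.

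The maps $j_T$ are bounded, so a subsequence converges to a $\theta_\infty$-equivariant map $j$. If $j$ were constant, $\theta_\infty(\pi_1Z_+)$ would fix a point of the sphere and so be solvable. This is impossible, because $\theta_\infty$ is faithful and $\pi_1Z_+$ is a nonabelian free group. By Hurwitz's theorem, $j$ is injective. Thus
$$\theta_\infty(\gamma)j(z_+)=j(\gamma z_+)\ne j(z_+).$$
On the other hand, every limit point of $q_T$ is fixed by $\theta_\infty(\gamma)$. So $|f_T(\zeta_+)-q_T|$ is bounded below along our subsequence. The same argument applies to $\zeta_-$.

Together with (5.3), this gives
$$e^{LG(\zeta_\pm)}=1+\frac{q_T-p_T}{f_T(\zeta_\pm)-q_T}=1+O(|L|).$$
Take logarithms, subtract, and use Lemma 5.2. We find an integer $k=k_T$ with
$$L\,(2iT+O(1))=2\pi ik .$$
Since $L\ne0$, we have $k\ne0$ for large $T$. Hence $\operatorname{Re}L^2\ge(1-o(1))\pi^2/T^2$. Substituting this and $\ell\le\pi/(2T)$ in (5.2) gives (5.1). ∎

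## 6. The volume estimates

**Proposition 6.1.** *For $X,Y\in\mathcal T$ and $0<\kappa<1$, there is $Z\in\mathcal T$ with*
$$\|\phi_Z\|_\infty\le\kappa\qquad\text{and}\qquad V_R(X,Z)+\kappa\,d_1(Z,Y)\le V_R(X,Y).$$

*Proof.* The function $F$ is continuous and nonnegative on the complete space $(\overline{\mathcal T},d_1)$. Ekeland's variational principle [Ek] gives $Z\in\overline{\mathcal T}$ such that $F(Z)+\kappa d_1(Z,Y)\le F(Y)$ and
$$F(Z)\le F(W)+\kappa\,d_1(Z,W)\quad\text{for all }W\in\overline{\mathcal T}.$$
Since $\kappa<1$, Proposition 5.1 forces $Z\in\mathcal T$. Differentiating the last inequality along paths through $Z$ gives $|dF(v)|\le\kappa\|v\|_1$ for all $v$. By (V1), this says $\|\phi_Z\|_\infty\le\kappa$. ∎

**Lemma 6.2.** *If $\|\phi_Z\|_\infty\le1/50$, then $V_R(X,Z)\ge d_2(X,Z)^2/150$.*

*Proof.* By (S2), $d_\infty(X,Z)<1/20$. Let $Z_t$ be the descending Weil–Petersson gradient flow of $F$ starting at $Z$. Its velocity is $-\bar\phi_{Z_t}/\rho$, which has Teichmüller norm at most $3/2$. So the flow exists for all time.

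For $0\le t\le1/15$ we have $d_\infty(X,Z_t)\le3/20$, and (S1) gives $\|\phi_{Z_t}\|_\infty<1/4$. By (S2) and Lemma 3.1,
$$d_2(X,Z_t)\le3\|\phi_{Z_t}\|_2 .$$
Put $d=d_2(X,Z)$, and let $\Lambda=\int_0^{1/15}\|\phi_{Z_t}\|_2\,dt$ be the length of this flow segment. Then $d_2(X,Z_t)\ge d-\Lambda$. Hence $\Lambda\ge(d-\Lambda)/45$, that is, $\Lambda\ge d/46$. Since $F\ge0$, the Cauchy–Schwarz inequality gives
$$F(Z)\ge\int_0^{1/15}\|\phi_{Z_t}\|_2^2\,dt\ge15\Lambda^2\ge\frac{d^2}{150}.\qquad∎$$

**Lemma 6.3.** $V_R(X,Y)\le C\,d_2(X,Y)^2$.

*Proof.* It suffices to show that $\|\phi_Y\|_2^2\le CF(Y)$ for all $Y$. Indeed, $\sqrt F$ is then $C$-Lipschitz for $d_2$, and it vanishes at $X$.

Put $\mu=\bar\phi_Y/\rho$, so $\|\mu\|_\infty\le3/2$. For complex $s$ with $|s|\le1/3$, let $h_s:Y\to Y_s$ be the quasiconformal map with coefficient $s\mu$. The tangent vector $\partial_sY_s$ is represented by a Beltrami differential of modulus $\frac{|\mu|}{1-|s\mu|^2}\circ h_s^{-1}$. With $\sigma=h_s^*dA_{Y_s}$, we get
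$$\|\partial_sY_s\|_2^2\le C\int_Y|\mu|^2\,d\sigma .$$

A $3$-quasiconformal self-map of the disk sends hyperbolic unit balls to sets of universally bounded diameter. So, in the universal cover, $\sigma(B(x,1))\le C$. The mean value inequality gives $|\mu(x)|^2\le C\int_{B(x,1)}|\mu|^2dA$ there. Integrate this against $\sigma$ over a fundamental domain, and exchange the integrals using group invariance. The result is
$$\int_Y|\mu|^2\,d\sigma\le C\|\phi_Y\|_2^2 .$$

By (V1), the nonnegative function $u(s)=F(Y_s)$ therefore satisfies
$$0\le\Delta u\le C\|\phi_Y\|_2^2,\qquad|\nabla u(0)|=\|\phi_Y\|_2^2 .$$
On a disk of radius $r\le1/3$, write $u$ as a nonnegative harmonic function minus the Green potential of $\Delta u$. At the origin, this potential is $O(r^2\sup\Delta u)$ and its gradient is $O(r\sup\Delta u)$. Harnack's gradient inequality for the harmonic part now gives
$$\|\phi_Y\|_2^2\le\frac{2F(Y)}r+Cr\|\phi_Y\|_2^2 .$$
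Take $r$ to be a small universal constant. ∎

### Proof of Theorem C

(1) Proposition 6.1 with $\kappa=1/50$, together with Lemma 6.2, gives a point $Z$ with
$$V_R(X,Y)\ge\tfrac1{150}d_2(X,Z)^2+\tfrac1{50}d_1(Z,Y).\tag{6.1}$$
Conversely, for every $Z$, Lemma 6.3 and (2.1) give $V_R(X,Y)\le Cd_2(X,Z)^2+\frac32d_1(Z,Y)$.

(2) The upper bound is (2.1). For the lower bound, take $Z$ from Proposition 6.1. Then $\kappa d_1(Z,Y)\le V_R(X,Y)$, and (S2) gives $d_1(X,Z)\le A\operatorname{artanh}2\kappa$.

(3) By [BrB, KM], the difference $V_C(f^{-n}X,f^nX)-2n\operatorname{vol}(M_f)$ is bounded in $n$. With (V2), this gives
$$\operatorname{vol}(M_f)=\lim_{n\to\infty}\frac{V_R(X,f^{2n}X)}{2n}.\tag{6.2}$$
Apply (2), let $n\to\infty$, and then let $\kappa\to1/2$. ∎

### Proof of Theorem A

Put $V=V_R(X,Y)$. By (6.1) and Theorem D,
$$d\le d_2(X,Z)+d_2(Z,Y)\le C(\sqrt V+V).$$
This is the lower bound, and it passes to $V_C$ by (V2). The upper bound follows from Lemma 6.3, (2.1) and $d_1\le\sqrt A\,d_2$.

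*Sharpness of the upper bound.* Realize $S$ as a regular cover of degree $g-1$ of a genus two surface. Lifting multiplies $V_R$ by $g-1$. It multiplies Weil–Petersson distances by $\sqrt{g-1}$, because its image is the fixed set of the deck group and is therefore convex. Lift a pair at distance $d/\sqrt{g-1}$. The lower bound in genus two shows that the lifted pair has
$$V_R\ge c\min\{d^2,\sqrt{g-1}\,d\}.$$

*Sharpness of the lower bound.* For $d\le1$ this is Lemma 6.3, so suppose $d\ge1$. Fix, independently of $g$, the following data:

- a one-holed torus $\Sigma$;
- a diffeomorphism $f$ of $\Sigma$, equal to the identity near $\partial\Sigma$, that induces a pseudo-Anosov class of the punctured torus with Weil–Petersson translation length $\tau>0$;
- a smooth path of conformal structures $J_t$ on $\Sigma$, constant near $\partial\Sigma$, with $J_1=f_*J_0$.

Embed $\Sigma$ in $S$. Extend $f$ by the identity, and extend $J_t$ by a fixed conformal structure. This gives a path from some $X$ to $fX$. By the Schwarz lemma, the hyperbolic metric of $(S,J_t)$ is bounded on $\operatorname{int}\Sigma$ by the complete hyperbolic metric of $(\operatorname{int}\Sigma,J_t)$. So the path has $d_1$-length at most $C$.

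Computing on the stratum where $\partial\Sigma$ is pinched, (W) gives $\tau_2(f)=\tau$. By subadditivity, $d_2(X,f^nX)\ge n\tau$. The concatenation of $\lceil d/\tau\rceil$ translates of our path therefore contains a point $Y$ with $d_2(X,Y)=d$ and $d_1(X,Y)\le Cd$. By (2.1), $V_R(X,Y)\le Cd$. ∎

## 7. The corollaries

### Proof of Corollary B

For closed surfaces, combine Theorem A with (6.2).

To treat punctures, we first show that every orientation-preserving diffeomorphism $h$ of a closed surface $S$ satisfies
$$\limsup_{n\to\infty}\frac{V_C(X,h^nX)}n\le v_3\|M_h\|.\tag{7.1}$$
Here $\|M_h\|$ is the simplicial volume, and $v_3$ is the volume of the regular ideal tetrahedron.

Fix a smooth fundamental cycle $z$ of $S$. Bertolotti and Frigerio [BF] prove that there are real $3$-chains $c_n$ in $S$ with
$$\partial c_n=h^n_*z-z,\qquad |c_n|_1/n\to\|M_h\|.$$
Adding a prism gives chains $c_n'$ in $S\times[0,1]$ with boundary $h^n_*z\times\{1\}-z\times\{0\}$ and the same limit of norms.

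The nearest point retractions from $X$ and $h^nX$ to the two boundary components of the convex core are $4$-Lipschitz homotopy equivalences [EM]. A homotopy between them carries $c_n'$ to a relative fundamental chain of the core. Straighten this chain. Its signed volume is then at most $v_3|c_n'|_1$ in absolute value.

This signed volume differs from $V_C(X,h^nX)$ by at most the volume of the geodesic homotopies that straighten the boundary simplices. The cycle $h^n_*z$ has the same geometry on $h^nX$ as $z$ has on $X$. So the boundary simplices are uniformly Lipschitz, and the difference is bounded independently of $n$. This proves (7.1).

Now let $f$ be pseudo-Anosov on a punctured surface. Represent it on the corresponding compact surface $\Sigma$ with boundary. Let $h$ be its double, acting on the double $S$ of $\Sigma$.

The manifold $M_h$ consists of two copies of $M_f$ glued along incompressible tori. Hence $v_3\|M_h\|=2\operatorname{vol}(M_f)$; see [So]. Computing on the stratum $\mathcal T(\Sigma)\times\mathcal T(\overline\Sigma)$, (W) gives $\tau_2(h)=\sqrt2\,\|f\|_{WP}$. Theorem A and (7.1) now give $c\sqrt2\,\|f\|_{WP}\le2\operatorname{vol}(M_f)$. ∎

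### Proof of Corollary E

Call $X$ and $Y$ *adjacent* if
$$\ell_Y(\gamma)\le e\cdot\max\{\ell_X(\gamma),1/10\}\quad\text{for all }\gamma\in P_X,$$
and the same holds with $X$ and $Y$ exchanged.

If $d_\infty(X,Y)\le1/20$, then $X$ and $Y$ are adjacent, since a $K$-quasiconformal map changes geodesic lengths by a factor of at most $K$.

They are also adjacent if $d_1(X,Y)<\delta_0$. Indeed, by (4.3), the map of §4 is $e$-Lipschitz wherever $i_0\ge1/100$. If $\gamma\in P_X$ has length at least $1/10$, it lies in that region, because it avoids the collars of the other short geodesics. If it is shorter, it is homotopic to a circle $\lambda=1/10$ in its own collar, and this circle lies in that region. The same reasoning applies with $X$ and $Y$ exchanged.

Suppose $X$ and $Y$ are adjacent, and realize $P_X$ and $P_Y$ by geodesics on $Y$. Both contain every simple closed geodesic of $Y$-length less than $1/10$. By the collar lemma, all their crossings occur at points of injectivity radius at least $1/20$.

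Each decomposition has total length $O(g^2)$, so it can be cut into $O(g^2)$ arcs of length at most $1/40$. Two such arcs cross at most once. Thus the intersection number satisfies $i(P_X,P_Y)\le Cg^4$. Lackenby and Yazdi [LY, Thm. 1.1] prove that $d_{\mathcal P}(P,P')\le Cg^2\log(2+i(P,P'))$. Hence adjacent points satisfy
$$d_{\mathcal P}(P_X,P_Y)\le Cg^2\log g .$$

For arbitrary $X$ and $Y$, apply Proposition 6.1 with $\kappa=1/50$. It gives $Z$ with $d_\infty(X,Z)<1/20$ and $d_1(Z,Y)\le50V_C(X,Y)$. So $X$ and $Y$ are joined by a chain of at most $C(V_C(X,Y)+1)$ adjacent pairs, and the corollary follows. ∎
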